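# Some Exotic Normal Subgroups of the Mapping Class Group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the Brendle–Margalit dichotomy conjecture for normal subgroups of mapping class groups in every genus at least 3. The proof includes a construction of convex cocompact surface subgroups.

## 1 Introduction

Brendle and Margalit showed in [BM] that a normal subgroup of the extended mapping class group $\mathrm{Mod}^\pm(S_g)$ with an element of small support has automorphism group $\mathrm{Mod}^\pm(S_g)$. At the other extreme lie the free normal subgroups of [DGO] and the normal right-angled Artin subgroups of [CMM]. Conjecture 1.6 of [BM] says that nothing else occurs: a normal subgroup either has automorphism group $\mathrm{Mod}^\pm(S_g)$ or is virtually an infinitely generated right-angled Artin group.

We give a counterexample for every $g\ge3$ (see Section 2.3 for statements). For $g\geq 4$ we also find normal subgroups which are purely pseudo-Anosov but not free.

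Our use of free products echoes the work of de la Nuez González, Perin and Sklinos on Shelah rank [NPS]. They use weak proper discontinuity to prove a dichotomy for the translates of a pseudo-Anosov axis, deduce that the group supported on a subsurface is a free factor of a larger group of mapping classes, and iterate. Here a similar dichotomy is proved for the translates of a convex cocompact orbit, and is iterated through a sequence of quotients. A last step, from a subsurface to the whole surface, gives a free product, which supplies the extra automorphisms. As we deal with normal closures, ping-pong is replaced by its version for spinning families [CMM], [CM]. The iteration is modelled on the height induction of Agol, Groves and Manning [AGM1].

The construction needs a convex cocompact surface subgroup. Farb and Mosher asked whether these exist [FM]. Kent and Leininger found purely pseudo-Anosov surface subgroups in [KL2], and left their convex cocompactness open. Knowing no reference that settles this, we prove in Section 6 that suitably chosen groups from their family are convex cocompact. This also gives surface bundles over surfaces with word hyperbolic fundamental group.

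## 2 Subgroups of mapping class groups

### 2.1 Definitions and first properties

We write $S_g$ for the closed surface of genus $g\geq 3$ and $T_n$ for the torus with $n$ punctures. A *surface group* is the fundamental group of a closed orientable hyperbolic surface.

Let $S$ be $S_g$, or $T_n$ with $n\ge 3$. The curve graph $\mathcal C(S)$ is hyperbolic [MM]. The action on it is acylindrical [Bo]: for every $r$ there is $D$ such that, given two vertices at distance at least $D$, only finitely many elements move both by at most $r$.

**Fact 2.1** ([KL1], [Ha], [BBKL]). *For a finitely generated torsion-free $H\le \mathrm{Mod}(S)$ the following are equivalent.*

1. *$H$ is convex cocompact, that is, its orbits in Teichmüller space are quasiconvex.*
2. *An orbit map $H\to\mathcal C(S)$ is a quasi-isometric embedding.*
3. *$H$ is undistorted and its nontrivial elements are pseudo-Anosov.*

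By *virtually special* we mean word hyperbolic and virtually compact special. Surface groups are virtually special, and virtually special groups are residually finite. We use Wise's malnormal special quotient theorem.

**Fact 2.2** ([Wi], [AGM2]). *Let $H_1,\dots,H_m$ be an almost malnormal collection of quasiconvex subgroups of a virtually special group $H$. There are finite index subgroups $\dot H_i\le H_i$ such that $H/\langle\!\langle K_1,\dots,K_m\rangle\!\rangle$ is virtually special whenever each $K_i\le\dot H_i$ is normal and of finite index in $H_i$.*

### 2.2 Spinning families

A *projection system* for a group $G$ is a $G$-set $\mathbb V$ with an invariant family of functions $d_v:(\mathbb V\setminus\{v\})^2\to[0,\infty)$. These are symmetric, satisfy the triangle inequality, and for some $\theta$ satisfy:

- $d_v(u,u)\le\theta$;
- $\min\{d_v(u,w),d_w(u,v)\}\le\theta$ for distinct $u,v,w$;
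- given $u,w$, only finitely many $v$ have $d_v(u,w)>\theta$.

We need two standard examples (see [BBF]). One is a family of pairwise overlapping subsurfaces, with subsurface projections. The other is a family of uniformly quasiconvex subsets of a hyperbolic graph whose closest point projections to one another are uniformly bounded. In both, $d_v(u,w)$ is the diameter of the union of the projections of $u$ and $w$ to $v$.

Subgroups $K_v\le\mathrm{Stab}(v)$ form an *$L$-spinning family* if $gK_vg^{-1}=K_{gv}$, and $d_v(u,ku)\ge L$ for all $u\ne v$ and $k\in K_v\setminus\{1\}$.

**Theorem 2.3** ([CMM, Theorem 1.6], [CM, Proposition 3.2]). *Given a projection system and $M>0$, there is $L$ such that the group $K$ generated by any $L$-spinning family has the following properties.*

1. *$K$ is the free product of the $K_v$, for $v$ in some set of representatives of $\mathbb V/K$.*
2. *There is a complexity function from $K$ to a well-ordered set with this property. If $k\in K$, $u\in\mathbb V$ and $ku\ne u$, then there are $v\in\mathbb V$ and $k_v\in K_v$ such that $k_vk$ has smaller complexity than $k$, and either $v\in\{u,ku\}$ or $d_v(u,ku)>M$.*

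These papers use the modified distances of [BBF]. They differ from ours by a bounded amount, which is absorbed in $L$.

### 2.3 Statement of the main results

**Theorem 2.4.** *Let $S$ be $S_g$ with $g\ge4$, or $T_{3k}$ with $k\ge1$.*

1. *$\mathrm{Mod}(S)$ contains a convex cocompact surface group.*
2. *For every $R$, some normal subgroup of $\mathrm{Mod}^\pm(S)$ contains a surface group, while each of its nontrivial elements is pseudo-Anosov and moves every vertex of $\mathcal C(S)$ by more than $R$.*

The extension of $\pi_1(S_g)$ by a convex cocompact group is word hyperbolic [Ha]. So for each $g\ge4$ there is an $S_g$-bundle over a closed hyperbolic surface with word hyperbolic fundamental group.

**Theorem 2.5.** *For every $g\ge3$ there is a normal subgroup $N$ of $\mathrm{Mod}^\pm(S_g)$, contained in $\mathrm{Mod}(S_g)$, which is a free product of infinitely many copies of a group containing a surface group and no $\mathbb Z^2$. In particular $\mathrm{Aut}(N)$ is uncountable, and no finite index subgroup of $N$ is a right-angled Artin group.*

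## 3 A dichotomy for cosets

Let $G$ act on a connected hyperbolic graph $X$ with base vertex $o$, and let $H\le G$. By a coset we mean a left coset $Y=gH$. Its orbit is $Yo=gHo$.

**Definition 3.1.** The triple $(G,X,H)$ is *tame* if:

- **(T1)** $H$ is finitely generated and $h\mapsto ho$ is a quasi-isometric embedding;
- **(T2)** for every $r$ there is $D$ such that, if $p,q\in Ho$ and $d(p,q)\ge D$, then only finitely many cosets have orbits passing within $r$ of both $p$ and $q$.

**Lemma 3.2.** *If $H$ is convex cocompact and torsion-free, then $(\mathrm{Mod}^\pm(S),\mathcal C(S),H)$ is tame.*

*Proof.* Fact 2.1 gives (T1). A coset as in (T2) can be written $gH$ with $d(go,p)\le r$ and $d(gho,q)\le r$ for some $h\in H$. By (T1) there are finitely many possible $h$. If $g$ and $g'$ go with the same $h$, then $g'g^{-1}$ moves $p$ and $q$ by at most $2r$, and acylindricity applies. ∎

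Fix a tame triple. All distance constants are taken to be integers. Suppose that triangles in $X$ are $\delta$-slim and that $Ho$ is $\sigma_0$-quasiconvex, and put $\sigma=\sigma_0+2\delta$. Slimness of quadrilaterals gives:

$(*)$ If $x,y$ are within $r$ of $Yo$, then each vertex of $[x,y]$ at distance more than $r+2\delta$ from both ends is within $\sigma$ of $Yo$.

For a nonempty set $c$ of cosets, let $G_c$ be the subgroup fixing every member of $c$, and let
$$A_c=\{x : d(x,Yo)\le\sigma\text{ for all }Y\in c\}.$$

The next lemma resembles the dichotomy of [NPS, Section 7], and rests on a similar pigeonhole argument.

**Lemma 3.3.** *There are $D\geq 1$ and a finite set $\mathcal N$ of cosets such that for every $c$, either $\operatorname{diam}A_c\le D$ or $A_c$ is unbounded. In the second case $c$ is finite and $G_c$ acts coboundedly on $A_c$. If moreover $H\in c$, then $c\subset h\mathcal N$ for every $h\in H$ with $d(ho,A_c)\le\sigma$.*

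*Proof.* Let $\mathcal N$ consist of the cosets $Y$ such that $A_{\{H,Y\}}$ contains vertices $x,y$ with $d(o,x)\le\sigma$ and $d(x,y)\ge D_0$. By $(*)$, the vertex of $[x,y]$ at distance $D_0$ from $x$ is within $\sigma'=2\sigma+2\delta$ of both $Ho$ and $Yo$. So $Yo$ passes within $2\sigma'$ of $o$ and of some $q\in Ho$ with $|d(o,q)-D_0|\le 2\sigma'$. There are finitely many such $q$. For large $D_0$, (T2) therefore shows that $\mathcal N$ is finite.

Suppose $\operatorname{diam}A_c\ge2D_0$. After translating, assume $H\in c$. Each $x\in A_c$ is within $\sigma$ of some $ho$ with $h\in H$, and is at distance at least $D_0$ from another vertex of $A_c$. Hence $h^{-1}c\subset\mathcal N$. Such sets $c$ are thus finite and fall into finitely many $H$-orbits.

If $h_1^{-1}$ and $h_2^{-1}$ induce the same map $c\to\mathcal N$, then $h_1h_2^{-1}\in G_c$. This proves coboundedness. Finally, take $D$ larger than $2D_0$ and than the finitely many finite diameters that occur. ∎

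The *height* of the triple is the largest size of a set $c$ with $A_c$ unbounded. It is $0$ if $H$ is finite.

Suppose $H$ is infinite, and let $\mathcal P$ be the family of sets $c$ that realize the height. Let $\hat X$ be obtained from $X$ by joining any two vertices that lie in a common $A_c$, $c\in\mathcal P$, and let $\hat d$ be its metric. Write $d_c(x,y)$ for the diameter of the closest point projection in $X$ of $\{x,y\}$ to $A_c$.

**Lemma 3.4.** *There is $B$ such that the following hold for all $c\in\mathcal P$.*

1. *$A_c$ is $B$-quasiconvex.*
2. *If $Y\notin c$, the projections of $A_{\{Y\}}$ to $A_c$ and of $A_c$ to $Yo$ have diameter at most $B$. Hence so does the projection of $A_{c'}$ to $A_c$, for $c'\in\mathcal P\setminus\{c\}$.*
3. *$\hat X$ is hyperbolic. Geodesics of $X$ and of $\hat X$ with the same ends are at Hausdorff distance at most $B$ in $\hat X$.*
4. *If $d_c(x,y)>B$, every geodesic of $\hat X$ from $x$ to $y$ has two consecutive vertices in $A_c$.*

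*Proof.* We enlarge $B$ as we go. Part (1) follows from $(*)$.

If either projection in (2) is large, a long geodesic runs uniformly close to both $A_c$ and $Yo$. By $(*)$ its middle part lies in $A_{c\cup\{Y\}}$. This set has diameter at most $D$, by Lemma 3.3 and the definition of height.

By (1), a geodesic of $X$ whose ends are adjacent in $\hat X$ has uniformly bounded diameter in $\hat X$. This is the hypothesis of the Kapovich–Rafi criterion [KR], and (3) is its conclusion.

For (4), suppose a geodesic $\gamma$ has no such pair. By (2), each edge of $\gamma$ moves the projection to $A_c$ by a bounded amount. Choose $\rho$ so that geodesics of $X$ which stay $\rho$-far from $A_c$ have bounded projection to it. The vertices of $\gamma$ within $\hat d$-distance $B+\rho$ of $A_c$ lie in a subsegment of length at most $2(B+\rho)+1$. For each of the at most two remaining subsegments, a geodesic of $X$ with the same ends stays $\rho$-far from $A_c$, by (3). So $d_c(x,y)$ is uniformly bounded. ∎

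## 4 Free products and normal closures

**Theorem 4.1.** *Let $(G,X,H)$ be tame, with $H$ virtually special. For every $R$ there is a normal subgroup $N$ of $G$ such that $H\cap N$ has finite index in $H$, and every nontrivial element of $N$ moves every vertex of $X$ by more than $R$.*

The proof is by induction on height. Assume for now that $H$ is infinite. We construct a quotient of smaller height.

### 4.1 The quotient

The sets $A_c$ with $c\in\mathcal P$, together with the single vertices of $X$, form a projection system. Choose $M>4B$ so large that $d_c(x,y)>M$ implies $d(x,y)>\max(R,2)$. Let $L$ be given by Theorem 2.3.

There are finitely many $H$-orbits of sets $c\in\mathcal P$ with $H\in c$. The stabilizer $H_c$ of such a set in $H$ contains $G_c$ with finite index. It is quasiconvex in $H$, since it acts coboundedly on $A_c$. For $c\ne c'$, the group $H_c\cap H_{c'}$ preserves the bounded projection of $A_{c'}$ to $A_c$, so it is finite. Thus Fact 2.2 applies to orbit representatives, and gives subgroups $\dot H_c$.

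Each $G_c$ is residually finite and acts metrically properly and coboundedly on $A_c$. Only finitely many of its conjugacy classes move some vertex of $A_c$ by less than $L$. We can therefore choose, equivariantly in $c\in\mathcal P$, finite index subgroups $K_c\le G_c$ such that:

- $K_c$ is normal in the stabilizer of $c$ in $G$;
- its nontrivial elements move every vertex of $A_c$ by at least $L$;
- $K_c\le\dot H_c$ for the representatives above.

With the trivial group at each vertex of $X$, this is an $L$-spinning family. Put
$$K=\langle K_c:c\in\mathcal P\rangle,\qquad K_H=\langle K_c:H\in c\rangle\le H.$$
Then $K$ is normal in $G$ and $H/K_H$ is virtually special. Bars denote images in $\bar G=G/K$ and in the graph $\bar X=\hat X/K$, whose metric is $\bar d$.

Since the groups at vertices are trivial, Theorem 2.3(2) gives:

$(**)$ If $x$ is a vertex, $k\in K$ and $kx\ne x$, there are $c\in\mathcal P$ and $k_c\in K_c$ such that $d_c(x,kx)>M$ and $k_ck$ has smaller complexity than $k$.

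**Lemma 4.2.** *Every nontrivial $k\in K$ moves every vertex of $X$ by more than $\max(R,2)$.*

*Proof.* By $(**)$ it suffices to show that $k$ fixes no vertex. If it fixes one, it moves the neighbours by at most $2$, and so fixes them too. Hence it acts trivially on $X$. By Lemma 3.4(2) it then fixes each $c\in\mathcal P$. So it normalizes a nontrivial free factor $K_c$ of $K$, and must belong to it. This contradicts the choice of $K_c$. ∎

### 4.2 Lifting polygons

We close up lifts of polygons by bending them, as in [DHS] and [CM]. Let $x_0,\dots,x_n$ be vertices of $X$. A *bend* consists of choosing $i$ and $c$ with $d_c(x_{i-1},x_i)>B$, and applying an element $k\in K_c$ to $x_i,\dots,x_n$.

A bend leaves the images in $\bar X$ unchanged, and every other consecutive pair is fixed or translated by $k$. For the pair $x_{i-1},x_i$ we have the following.

**(a)** Any geodesic of $\hat X$ between them becomes a path of no greater length with the same image in $\bar X$. Indeed, it has consecutive vertices $p,q\in A_c$ by Lemma 3.4(4), and we apply $k$ from $q$ onwards.

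**(b)** If both lie in $A_{\{Y\}}$, then $Y\in c$ by Lemma 3.4(2), so $k$ fixes $Y$. If $Y=H$, then $k\in K_H$.

**Lemma 4.3.** *If $n\le4$ and $x_n\in Kx_0$, then finitely many bends achieve $x_n=x_0$.*

*Proof.* Suppose $x_n=kx_0\ne x_0$, and take $c,k_c$ from $(**)$. Since $M>4B$, some $i$ has $d_c(x_{i-1},x_i)>B$. Bending there by $k_c$ lowers the complexity of $k$. ∎

**Lemma 4.4.** *The graph $\bar X$ is hyperbolic, $\bar H=H/K_H$, and $(\bar G,\bar X,\bar H)$ satisfies (T1).*

*Proof.* Lift the sides of a geodesic triangle of $\bar X$ one after another. Lifts of geodesics are geodesics. By Lemma 4.3 and (a), the triangle is the image of a geodesic triangle of $\hat X$, so it is uniformly slim.

If $h\in H\cap K$, apply Lemma 4.3 to $(o,ho)$. By (b) we get $k\in K_H$ with $kho=o$, and $kh=1$ by Lemma 4.2. Thus $H\cap K=K_H$.

Now let $h\in H$ and $m=\bar d(\bar o,\bar h\bar o)$. Apply Lemma 4.3 to $(o,ho,x_2)$, where $x_2\in Ko$ and $\hat d(ho,x_2)=m$. By (a) and (b), after multiplying $h$ by an element of $K_H$ there is a path $o=z_0,\dots,z_m=ho$ in $\hat X$. Choose $h_j\in H$ with $h_jo$ closest to $z_j$ in $X$, taking $h_0=1$ and $h_m=h$.

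If $z_{j-1},z_j$ are adjacent in $X$, or lie in some $A_c$ with $H\notin c$, then $d(h_{j-1}o,h_jo)$ is uniformly bounded. Otherwise they lie in some $A_c$ with $H\in c$. As $K_c$ acts coboundedly on $A_c$, the distance $d(h_{j-1}o,kh_jo)$ is then uniformly bounded for some $k\in K_c$. In both cases $\bar h_{j-1}^{-1}\bar h_j$ lies in a fixed finite set. So $\bar h$ has word length $O(m+1)$. ∎

**Lemma 4.5.** *Given $r$, there are $r_1\le r_2\le\cdots$ with the following property. Let $\bar p,\bar q$ be within $r$ of the orbits of cosets $\bar Y_1,\dots,\bar Y_j$ of $\bar H$, with $\bar d(\bar p,\bar q)\ge2r_j$. Then there are lifts $Y_i$ of the $\bar Y_i$ and $x,y\in A_{\{Y_1,\dots,Y_j\}}$ with $\bar d(\bar x,\bar p)\le r_j$ and $\bar d(\bar y,\bar q)\le r_j$.*

*Proof.* For $j=1$ take $r_1=r$. Suppose $x_0,x_1$ are the two vertices obtained for $j-1$, and put
$$s=r+r_{j-1},\qquad t=s+B+\sigma+2\delta+1,\qquad r_j=r_{j-1}+t.$$
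By lifting paths we find a lift $Y_j$, vertices $x_2,x_3\in Y_jo$, and $x_4\in Kx_0$, with $\hat d(x_1,x_2)\le s$ and $\hat d(x_3,x_4)\le s$. Bend until $x_4=x_0$. By (a) and (b) these conditions persist, possibly with another lift $Y_j$, and $x_0,x_1$ remain in $A_{\{Y_1,\dots,Y_{j-1}\}}$.

Consider the geodesic quadrilateral of $X$ with these corners. Let $z\in[x_0,x_1]$ have $\hat d$-distance at least $t$ from both ends. By Lemma 3.4(3), $z$ is not within $2\delta$ of $[x_1,x_2]$ or $[x_3,x_0]$. So it is within $2\delta$ of $[x_2,x_3]$, and hence within $\sigma$ of $Y_jo$. By $(*)$ it lies in $A_{\{Y_1,\dots,Y_j\}}$.

Since $\hat d(x_0,x_1)\ge2t$, we may take for $x,y$ vertices of $[x_0,x_1]$ at $\hat d$-distance exactly $t$ from $x_0$ and $x_1$ respectively. ∎

**Corollary 4.6.** *The triple $(\bar G,\bar X,\bar H)$ is tame and has smaller height than $(G,X,H)$.*

*Proof.* Let $\bar p,\bar q\in\bar H\bar o$ be more than $2r_2+D$ apart, and let $\bar Y\bar o$ pass within $r$ of both. Apply Lemma 4.5 to $\bar H,\bar Y$, and translate by $K$ so that the first lift is $H$. Then $A_{\{H,Y\}}$ has diameter greater than $D$. By Lemma 3.3, $Y\in h\mathcal N$ for some $h\in H$ with $\bar d(\bar h\bar o,\bar p)\le r_2+\sigma$. There are finitely many such $\bar h$, which proves (T2).

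Now let $j$ be the height of $(G,X,H)$, and apply Lemma 4.5 to $j$ distinct cosets. Their lifts form a set $c$ of size $j$. Either $\operatorname{diam}A_c\le D$, or $c\in\mathcal P$ and $A_c$ has diameter $1$ in $\hat X$. Hence $\bar d(\bar p,\bar q)\le2r_j+D$. So for every $r$, the $r$-neighbourhoods of the $j$ orbits have bounded intersection. ∎

*Proof of Theorem 4.1.* If $H$ is finite, take $N=1$. Otherwise $\bar H$ is virtually special by Lemma 4.4, and induction gives a normal subgroup $\bar N$ of $\bar G$. Its preimage $N$ meets $H$ in a subgroup of finite index. If $n\in N$ moves a vertex of $X$ by at most $R$, then $\bar n$ does the same in $\bar X$. So $n\in K$, and $n=1$ by Lemma 4.2. ∎

## 5 Proof of the main results

Both theorems depend on the following proposition, whose proof occupies Section 6.

**Proposition 5.1.** *$\mathrm{Mod}(T_3)$ contains a convex cocompact surface group $\Sigma$.*

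### 5.1 Proof of Theorem 2.4

The surface $T_{3k}$ is an unbranched cover of $T_3$. For $g\ge4$ we follow [KL2] and present $S_g$ as a cover of the torus branched over three points, all of whose preimages are ramified.

To do so, write $2g-2=3d-m$ with $m\in\{3,4,5\}$. Then $(d,m)=(3,3)$ if $g=4$, and $d\ge4$ otherwise. Prescribe local degrees $(2,d-2)$ over $m-3$ of the points, and $(d)$ over the others. Over a torus, any branch data with even total ramification are realized by a connected cover [Hu]. This cover has genus $g$.

In both cases, integrable holomorphic quadratic differentials on $T_3$ pull back to such differentials on $S$. So the induced map of Teichmüller spaces is an isometric embedding taking geodesics to geodesics. A finite index subgroup of $\Sigma$ lifts, up to the finite deck group. Since mapping class groups are virtually torsion-free, a further finite index subgroup lifts isomorphically to a subgroup $H\le\mathrm{Mod}(S)$. The embedding is equivariant, so $H$ has quasiconvex orbits. This proves (1).

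Apply Lemma 3.2 and Theorem 4.1 to $H$. Intersect the resulting group with a torsion-free finite index subgroup of $\mathrm{Mod}(S)$ that is normal in $\mathrm{Mod}^\pm(S)$. The intersection contains a finite index subgroup of $H$. Its nontrivial elements have infinite order, and none of their nonzero powers fixes a curve, so they are pseudo-Anosov. This proves (2). ∎

### 5.2 Proof of Theorem 2.5

Since $g\ge3$, there is a multiple $n$ of $3$ with $g-1<n\le2g-2$. Let $Z$ be a torus with $n$ boundary components. Join these in pairs by annuli, using one pair of pants if $n$ is odd, and add handles outside $Z$ until the genus is $g$. This embeds $Z$ essentially in $S_g$.

As $|\chi(Z)|>g-1$, no translate of $Z$ lies in the complement of $Z$. No translate is properly nested in $Z$ either. So the translates overlap pairwise and form a projection system $\mathbb V$.

**Lemma 5.2.** *There is a normal subgroup $E$ of $\mathrm{Stab}(Z)\le\mathrm{Mod}^\pm(S_g)$, supported on $Z$, which the restriction map $q:\mathrm{Stab}(Z)\to\mathrm{Mod}^\pm(T_n)$ sends isomorphically onto a subgroup of finite index.*

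*Proof.* The mapping class group of the one-holed torus has abelianization $\mathbb Z$, in which the boundary twist is $12$. Capping all boundary components of $Z$ but one, in each of the $n$ ways, gives a homomorphism $\mathrm{Mod}(Z,\partial Z)\to\mathbb Z^n$. It sends the group of boundary multitwists isomorphically onto $(12\mathbb Z)^n$.

Its kernel $E$ is invariant under all homeomorphisms of $Z$ and contains no nontrivial boundary multitwist. So $E$ injects into both $\mathrm{Mod}(S_g)$ and $\mathrm{Mod}(T_n)$. Its image has index at most $12^n$ in the pure mapping class group of $T_n$. ∎

Let $\tau$ be the Dehn twist about a curve $a$ crossing $\partial Z$. There is $M$ such that
$$d_v(Z,\tau^mZ)\le M\quad\text{for all } m\in\mathbb Z \text{ and } v\in\mathbb V\setminus\{Z,\tau^mZ\}.$$
Indeed, if $a$ misses $v$, the two projections coincide. Otherwise both are uniformly close to the projection of $a$, because $i(a,\tau^m\partial Z)$ is constant. Let $L$ correspond to $M$ in Theorem 2.3.

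Let $N_0$ be the subgroup given by Theorem 2.4(2) for $T_n$ and $R=L$, and put $K_Z=E\cap q^{-1}(N_0)$. This group is normal in $\mathrm{Stab}(Z)$ and isomorphic to a finite index subgroup of $N_0$. It contains a surface group. It contains no $\mathbb Z^2$, as centralizers of pseudo-Anosov elements are virtually cyclic.

The conjugates of $K_Z$ form an $L$-spinning family. So its normal closure $N$ is a free product of copies of $K_Z$, one for each $N$-orbit in $\mathbb V$.

We claim that the subsurfaces $\tau^mZ$ lie in distinct $N$-orbits. If not, choose $k\in N$ of least complexity such that $(Z,kZ)$ is a translate of $(Z,\tau^mZ)$ for some $m\ne0$. Apply Theorem 2.3(2). By the choice of $M$ we have $v\in\{Z,kZ\}$. But then $(Z,k_vkZ)$ is again a translate of $(Z,kZ)$, contradicting minimality.

So there are infinitely many free factors, and permuting them gives uncountably many automorphisms of $N$. By the Kurosh theorem $N$ contains no $\mathbb Z^2$, so any right-angled Artin subgroup of $N$ is free. Every finite index subgroup of $N$ contains a surface group, and so is not free. ∎

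## 6 Finding a surface group

### 6.1 The Kent–Leininger representation

Let $f=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ act on $T=\mathbb R^2/\mathbb Z^2$. Its mapping torus on $T\setminus\{0\}$ is the figure-eight knot complement $M_8$. We have $\Gamma=\pi_1(M_8)=F\rtimes\mathbb Z$, where $F=\pi_1(T\setminus\{0\})$ is free of rank two. The group $\Gamma$ is torsion-free and has finite index in $\mathrm{PSL}_2(\mathbb Z[\omega])$, where $\omega=e^{2\pi i/3}$ (see [MR]).

Both $f$ and $f-1$ lie in $\mathrm{GL}_2(\mathbb Z)$. So the points $0,z,fz$ are distinct for $z\ne0$. This triple depends $f$-equivariantly on $z$, and thus defines a $T_3$-bundle over $M_8$. Let $\Delta:\Gamma\to\mathrm{Mod}(T_3)$ be its monodromy.

Forgetting the point $fz$ gives the Birman embedding $\iota:\Gamma\to\mathrm{Mod}(T_2)$. The class $\iota(g)$ acts on $F=\pi_1(T\setminus\{0\},z)$ as conjugation by $g$. The construction and the next lemma are from [KL2]; we include a proof for completeness.

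**Lemma 6.1.** *If $g\in\Gamma$ is loxodromic, then $\Delta(g)$ is pseudo-Anosov.*

*Proof.* Forgetting any one of the three points gives $\iota$ precomposed with an automorphism of $\Gamma$ induced by a homeomorphism of $M_8$. The homeomorphism is $1$, $f$ or $f-1$; in the last case translate $(z,fz)$ to $(0,(f-1)z)$. In particular $\Delta(g)$ has infinite order. Suppose that, after passing to a power, it fixes a curve $u$.

If $u$ separates, it bounds a disc containing at least two marked points. Keep two of these and forget the remaining marked point. The disc determines a peripheral element of $F$, and the corresponding image of $g$ commutes with it. So $g$ is parabolic.

If $u$ does not separate, its slope $s$ is preserved, so $g\in F$. Then $\Delta(g)$ pushes $z$ along $g$ and $fz$ along $f(g)$. A point push preserving $u$ normalizes the fundamental group of the complement of $u$, which is its own normalizer in $F$. So $g$ can be homotoped off curves of both slopes $s$ and $f^{-1}s$. These fill $T\setminus\{0\}$, so $g$ is again parabolic. ∎

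It remains to find an undistorted surface group. We choose one which stays away from the *primitive axes*, meaning the axes in $\mathbb H^3$ of the primitive elements of $F$.

### 6.2 Primitive axes

The commutator of a basis $a,b$ of $F$ is parabolic, and has trace $-2$ because $F$ is irreducible. Hence, for any lifts to $\mathrm{SL}_2(\mathbb C)$, the traces $x,y,z$ of $a,b,ab^{-1}$ satisfy the Markoff equation $x^2+y^2+z^2=xyz$.

**Lemma 6.2.** *The axes of the two elements of a basis of $F$ are at distance at most $\operatorname{arcsinh}4$.*

*Proof.* Their complex distance $\lambda$ satisfies the standard identity
$$(\operatorname{tr}^2a-4)(\operatorname{tr}^2b-4)\sinh^2\lambda=4(\operatorname{tr}[a,b]-2)=-16.$$
The first two factors are nonzero elements of $\mathbb Z[\omega]$, so $|\sinh\lambda|\le4$. ∎

The next lemma is an analogue of the Birman–Series theorem on the sparsity of simple geodesics [BS]. Fix $o\in\mathbb H^3$, and metrize the space of geodesics by their endpoints.

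**Lemma 6.3.** *There are a compact set $\mathcal L$ of geodesics and a constant $C$ such that:*

1. *for each point $p$ on a primitive axis $\ell$, some $g\in\Gamma$ has $d(p,go)\le C$ and $g^{-1}\ell\in\mathcal L$;*
2. *$\mathcal L$ is covered by $O(\log^4(1/\varepsilon))$ balls of radius $\varepsilon$, as $\varepsilon\to0$.*

*Proof.* Put $e_n=(f-1)^n(0,1)$. Since $(f-1)^2=f$, we have $e_{n+2}=fe_n=e_n+e_{n+1}$. The cones spanned by the pairs $\pm(e_n,e_{n+2})$ tile the complement of the eigenlines of $f$. For $n=0,1$, choose a basis $u_n,v_n$ of $F$ with homology classes $e_n,e_{n+2}$.

A primitive element is determined up to conjugacy by its homology class. If that class has nonnegative coordinates in a basis, the element is conjugate to a Christoffel word in that basis [OZ]. So up to inversion and conjugation in $\Gamma$, every primitive element is a Christoffel word in $u_0,v_0$ or in $u_1,v_1$.

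*Traces.* Let $P$ and $P'$ be the squared traces of the classes $e_n$ for even and odd $n$ respectively. They are nonzero, and the Markoff equation gives
$$(2P+P')^2=P^2P',\qquad(2P'+P)^2=PP'^2.$$
It follows that $P^3=P'^3$. If $P=P'$, then $P=9$ and $F$ is Fuchsian, which is impossible for a nontrivial normal subgroup of $\Gamma$. Otherwise $\{P,P'\}=\{x^2,\bar x^2\}$, where $x=2+\omega$.

Let $(u,v)$ be either of our bases. After choosing signs and possibly taking complex conjugates, $\operatorname{tr}u=\operatorname{tr}v=x$. The Markoff equation then gives $\operatorname{tr}uv^{-1}=2+\bar x^2/x^2=\bar x$. These three traces determine the pair up to conjugacy, so it is conjugate to
$$\begin{pmatrix}\alpha&\beta\\-\beta&\gamma\end{pmatrix},\ \begin{pmatrix}\alpha&-\beta\\ \beta&\gamma\end{pmatrix},\qquad\alpha=\frac{5+3\sqrt{-3}}4,\quad\gamma=\frac{1-\sqrt{-3}}4,\quad\beta^2=\frac{1+\sqrt{-3}}8.$$

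*Positive words.* Here $|\alpha|=\sqrt{13}/2$ and $|\beta|=|\gamma|=1/2$. If $|z_2|\le|z_1|$, either matrix sends $(z_1,z_2)$ to a vector $(z_1',z_2')$ with $|z_1'|\ge1.3|z_1|$ and $|z_2'|\le|z_1|$. So a positive word of length $m$ has norm at least $1.3^m$. Bi-infinite positive words in $u,v$ therefore trace uniform quasigeodesics through $o$ in the orbit $\Gamma o$.

Let $\mathcal L$ be the closure of the set of geodesics obtained in this way from periodic repetitions of Christoffel words, in either basis and with any origin. Stability of quasigeodesics gives compactness and (1).

*Counting.* The $i$-th letter of such a word is determined by $\lfloor(i+1)s+t\rfloor-\lfloor is+t\rfloor$, for some $(s,t)\in[0,1]^2$. The letters with $|i|\le m$ depend only on the position of $(s,t)$ relative to $O(m^2)$ lines. So there are $O(m^4)$ possibilities for them. Words which agree for $|i|\le m$ give geodesics at distance exponentially small in $m$. This proves (2). ∎

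### 6.3 Choosing a plane

Let $V$ be the real vector space of Hermitian $2\times2$ matrices, with the form $Q=-\det$ of signature $(3,1)$. We use the associated hyperboloid model of $\mathbb H^3$. The group $\Gamma$ acts by $v\mapsto gvg^*$, and preserves the lattice $\Lambda$ of matrices with entries in $\mathbb Z[\omega]$.

A vector with $Q(v)>0$ defines a plane $\Pi_v=v^\perp\cap\mathbb H^3$. A geodesic $\ell$ lies in $\Pi_v$ exactly when $v$ belongs to the positive definite $2$-plane $\ell^\perp$. The following count uses the simplex argument from Diophantine approximation.

**Lemma 6.4.** *The integers $Q(v)$, where $v\in\Lambda$ is primitive and $\Pi_v$ contains a member of $\mathcal L$, form a set of density zero.*

*Proof.* Identify $\Lambda$ with $\mathbb Z^4$ and use the Euclidean norm. Measure the distance between $2$-planes by the angle between their Plücker lines. The set $\mathcal W=\{\ell^\perp:\ell\in\mathcal L\}$ is compact and satisfies the covering bound of Lemma 6.3. On its members, $Q(v)$ is uniformly comparable to $|v|^2$. So it suffices to show that the primitive vectors of length at most $t$ in $\bigcup\mathcal W$ give $o(t^2)$ values of $Q$.

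Cover $\mathcal W$ by $O(\log^4t)$ balls of radius $t^{-7}$, and consider the vectors coming from one ball. The exterior product of any three has norm $O(t^{-4})$. Being integral, it vanishes for large $t$. The balls whose vectors span a line contribute $O(\log^4t)$ values in all.

For each other ball, the vectors span a rational plane $U$. Let $\operatorname{ht}U\le t^2$ be the covolume of $U\cap\Lambda$. The exterior product of two independent vectors from the ball has norm at least $1$, so $U$ is within $O(t^{-5})$ of $\mathcal W$.

Distinct rational planes with $\operatorname{ht}\le h$ are at least $h^{-2}$ apart. For $1\le h\le2t^2$ this is much larger than $t^{-5}$. Hence only $O(\log^4(2h))$ of our planes have $\operatorname{ht}U\le h$.

Each $U$ is spanned by lattice vectors of length at most $t$, so it contains $O(t^2/\operatorname{ht}U)$ such vectors. Summing over dyadic ranges, the planes with $\operatorname{ht}U\ge h_0$ contribute $O(t^2h_0^{-1/2})$ values.

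There are finitely many rational planes with $\operatorname{ht}U<h_0$. Those which occur for arbitrarily large $t$ belong to $\mathcal W$, so $Q$ is positive definite on them. A positive definite integral binary form represents a set of integers of density zero [Be]. These planes thus contribute $o(t^2)$ values. Let $t\to\infty$ and then $h_0\to\infty$. ∎

Choose a positive integer $m\equiv2\pmod3$ outside the set of Lemma 6.4. Let $\Pi=\Pi_v$ for the primitive vector $v=\operatorname{diag}(1,-m)$. Since $Q(v)=m$, no $\Gamma$-translate of $\Pi$ contains a member of $\mathcal L$.

As $m$ is not a norm from $\mathbb Q(\sqrt{-3})$, the stabilizer of $\Pi$ in $\Gamma$ acts cocompactly on $\Pi$ [MR, §9.6]. Let $\Sigma$ be its subgroup preserving the orientation of $\Pi$. This is a surface group whose nontrivial elements are loxodromic.

**Lemma 6.5.** *The closest point projections of the primitive axes to $\Pi$ have uniformly bounded diameter.*

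*Proof.* Otherwise there are primitive axes $\ell_n$ containing segments of length tending to infinity which stay uniformly close to $\Pi$. Translating by $\Sigma$, we may assume that the midpoints of these segments are bounded. A subsequence of the $\ell_n$ then converges to a geodesic $\ell\subset\Pi$. By Lemma 6.3(1) and discreteness, a further subsequence lies in a single translate $g\mathcal L$. So $g^{-1}\ell$ is a member of $\mathcal L$ contained in $g^{-1}\Pi$, a contradiction. ∎

### 6.4 Proof of Proposition 5.1

We construct a coarse retraction, in the spirit of [DKL]. To each basis of $F$ assign the union of the projections to $\Pi$ of its two axes. By Lemmas 6.2 and 6.5, these sets have diameter at most some constant $C'$. Two bases which differ by an elementary Nielsen transformation have an element in common, so their sets meet.

Fix a basis. Suppose that $g\in\Sigma$, and that conjugation by $g$ on $F$ is a product of $k$ elementary Nielsen transformations. The set assigned to the conjugated basis is the $g$-translate of the set assigned to the original one, and the two are within $C'k$ of each other. Since $\Sigma$ acts properly and cocompactly on $\Pi$, the word length of $g$ in $\Sigma$ is $O(k+1)$.

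Forgetting the point $fz$ gives a homomorphism from the pure mapping class group of $T_3$ to $\mathrm{Aut}(F)$, which sends $\Delta(g)$ to conjugation by $g$. Homomorphisms are Lipschitz for word metrics, so $\Delta(\Sigma)$ is undistorted in $\mathrm{Mod}(T_3)$. Its nontrivial elements are pseudo-Anosov by Lemma 6.1. By Fact 2.1 it is convex cocompact. ∎
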